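\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[noabbrev,capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\bd}{\overline{d}}

\begin{document}

\title{Incremental Shortest Paths with Negative Lengths\\ and Topological Sorting in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We maintain approximate single-source shortest paths in a directed graph under $m$ edge insertions, when the lengths are integers in $[-W,W]$ and no negative cycle forms. For every $\eps\in(0,1]$, a deterministic data structure with total time $m^{1+o(1)}\eps^{-1}\log W$ keeps a tree whose path to each vertex has length at most $\ell(P)+\eps\sum_{e\in P}|\ell_e|$ for every competing path $P$. Almost-linear time was previously known only for positive lengths [Liu, 2025; Cui-Li-Miao-Wang, 2026]. For polynomially bounded lengths we also maintain an exactly feasible vertex potential, with total update time $m^{1+o(1)}$ and query time $m^{o(1)}$. This gives almost-linear time incremental topological sorting, a problem left open by [Chen-Kyng-Liu-Meierhans-Probst Gutenberg, 2024] and by Liu.
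\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper concerns single-source shortest paths (SSSP) in a directed graph that grows by edge insertions. For positive lengths, the $(1+\eps)$-approximate problem is now well understood. After a series of polynomial improvements \cite{ES81,PVW20,KMP22}, Liu \cite{Liu25} achieved total time $m^{1+o(1)}\log W$ for $\eps\ge\exp(-(\log m)^{0.99})$. Cui, Li, Miao and Wang \cite{CLMW26} then obtained $m^{1+o(1)}\eps^{-1}\log W$ for every $\eps$, with path reporting, as well as the same bound for distance estimates under deletions. Both papers use the dynamic interior point methods (IPMs) developed in \cite{CKLPPS22,BLS23,CKLMP24,BCK+24}.

These incremental algorithms have two limitations. They require positive lengths, which rules out basic problems such as longest paths in an acyclic graph. They also do not produce a feasible potential, which is the dual solution of a shortest path problem. With negative lengths a feasible potential is nontrivial to maintain: when every length is $-1$, it is a topological order. We remove both limitations.

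With lengths of both signs, a multiplicative guarantee is too much to ask for. It reveals the sign of each distance, so attaching a new leaf to $v$ by an edge of length $-t$ compares $d_G(s,v)$ with $t$. Binary search then gives exact distances, for which there are conditional lower bounds \cite{SVXY25}. We instead compete with the exact distances in the graph where each length $\ell_e$ is perturbed to $\ell_e+\eps|\ell_e|$. For a path $P$, write $|\ell|(P)=\sum_{e\in P}|\ell_e|$.

\begin{theorem}
\label{thm:main}
Let $0<\eps\le1$ and $W\ge2$. Let $G$ be a directed graph with source $s$ that undergoes $m$ edge insertions, has integer lengths in $[-W,W]$, and never contains a negative cycle. A deterministic data structure explicitly maintains estimates $\wt d:V\to\R\cup\{\infty\}$ and the parent pointers of a tree rooted at $s$ that spans the reachable vertices. The tree path $\pi_{s,v}$ satisfies
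\[
d_G(s,v)\le \ell(\pi_{s,v})\le \wt d(v)\le \min_{P:\,s\to v}\big(\ell(P)+\eps\,|\ell|(P)\big),
\]
and can be reported in time $O(|\pi_{s,v}|)$. The total update time is $m^{1+o(1)}\eps^{-1}\log W$.
\end{theorem}

For positive lengths the right side is $(1+\eps)d_G(s,v)$, so \cref{thm:main} contains the incremental theorems of \cite{Liu25,CLMW26}. After negating the lengths, it also maintains a $(1-\eps)$-approximate \emph{longest} path from $s$ to every vertex of an acyclic graph with nonnegative lengths. To our knowledge, almost-linear time with negative lengths was known only for a single pair of vertices and a fixed threshold \cite{CKLMP24}.

Our second result maintains the dual solution, with no approximation.

\begin{theorem}
\label{thm:dual}
Let $G$ be a directed graph that undergoes $m$ edge insertions, has integer lengths of absolute value $m^{O(1)}$, and never contains a negative cycle. A deterministic data structure with total update time $m^{1+o(1)}$ maintains a function $\phi:V\to\R$ such that
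\[
\phi(v)-\phi(u)\le\ell_e\qquad\text{for every edge }e=(u,v),
\]
with equality exactly when $e$ lies on a cycle of length zero. Any value $\phi(v)$ can be queried in worst-case time $m^{o(1)}$, and $\phi$ changes only at insertions.
\end{theorem}

\begin{corollary*}
Under $m$ arbitrary edge insertions, a topological order of the strongly connected components of a directed graph can be maintained deterministically in total time $m^{1+o(1)}$. Two vertices can be compared in this order in worst-case time $m^{o(1)}$.
\end{corollary*}

The best previous bounds for incremental topological sorting were $O(m^{3/2})$ \cite{HKMST12}, $O(n^2\log n)$ \cite{BFGT16}, and a randomized $\wt O(m^{4/3})$ \cite{BC18,BK20}. The work \cite{CKLMP24} maintains the components themselves in almost-linear time but does not order them, and the question is raised again in \cite{Liu25}. For general lengths, \cref{thm:dual} solves a growing system of difference constraints. The classical algorithm for this runs one Dijkstra computation per constraint \cite{RSJM99}. For polynomially bounded lengths, the promise in both theorems can be checked at no extra asymptotic cost, since \cite{CKLMP24} detects the first negative cycle.

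\paragraph{Preliminaries.} We assume that $m$ is known, is large, and also bounds the number of vertices. We discard self-loops and count arithmetic operations at unit cost. For $y:V\to\R$ and $e=(u,v)$, put $\nabla_ey=y(v)-y(u)$. A \emph{circulation} is a real vector on the edges that conserves flow at every vertex. Given labels $D:V\to\R\cup\{\infty\}$, to \emph{relax} $e=(u,v)$ is to set $D(v)\gets\min\{D(v),D(u)+\ell_e\}$.

\section{Overview}
\label{sec:overview}

We first state the single-scale result behind \cref{thm:main} and list the tools we import. We then describe the two new ideas, one for each theorem.

\subsection{Reduction to a single scale}

It suffices to treat paths with $|\ell|(P)\approx L$, up to additive error $\eps L$, for each power of two $L$. Normalize $L=1$. A vertex whose label has reached $-3$ needs no further attention at this scale, and the following theorem is allowed to give up on it.

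\begin{theorem}
\label{thm:scale}
Let $1/(2m)\le\eps\le1$. Consider a graph under $m$ edge insertions, with lengths in $[-1,1]$ and no negative cycle, together with a growing set of \emph{seed} vertices. There is a deterministic algorithm that maintains labels $D$ and a growing set $K$ of \emph{retired} vertices. The labels start at $\infty$. They change only by relaxing edges, and by setting $D(u)\gets\min\{D(u),0\}$ when $u$ becomes a seed. After each update:
\begin{enumerate}
\item $D(v)\le-3$ for every $v\in K$. \label{item:retired}
\item If a path $P$ from a seed to $v$ avoids $K$ and $|\ell|(P)\le1$, then $D(v)\le\ell(P)+\eps$. \label{item:paths}
\end{enumerate}
The total time is $m^{1+o(1)}\eps^{-1}$.
\end{theorem}

Paths that meet $K$ are handled by a second copy of the same algorithm. It is seeded at $K$ and uses the lengths $\max\{\ell_e,0\}$, so it never retires anything. The details are in \cref{sec:main}.

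\subsection{Prior work on dynamic interior point methods}

We use two data structures of \cite{CKLMP24}. Let $\gamma=e^{O(\log^{167/168}m\,\log\log m)}$ bound the overhead of both. They take time $m\gamma$ to initialize and accept polynomially many operations, as one may rebuild them after every $m$ operations.

\begin{theorem}[{Min-ratio cycle solver, \cite[Definition 3.7 and Theorem 3.8]{CKLMP24}}]
\label{thm:solver}
Fix $q,\xi\in[m^{-o(1)},1]$. Consider a dynamic graph with $O(m)$ edges, each with a weight $\wt w_e\in[m^{-O(1)},m^{O(1)}]$, a polynomially bounded gradient $\wt g_e$, and a flow $f_e$. A deterministic data structure supports the following in amortized time $m^{o(1)}$.
\begin{itemize}
\item Insert or delete an edge, or read or overwrite its three values.
\item \textsc{ApplyCycle}: either certify that $\wt g^\top\Delta\ge-\gamma q\sum_e\wt w_e|\Delta_e|$ for every circulation $\Delta$, or add to $f$ a circulation $\Delta$ with $\sum_e\wt w_e|\Delta_e|=\xi$ and $\wt g^\top\Delta\le-q\xi$. In the second case it reports an amortized $m^{o(1)}$ edges. The flow on an unreported edge $e$ is within $\xi/\wt w_e$ of its value when $e$ was last written or reported.
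\end{itemize}
\end{theorem}

The interface printed in \cite{CKLMP24} overwrites only edges that have just been reported, which is all that their IPM needs. Their underlying min-ratio cycle structure is fully dynamic, and we use the solver in that generality.

\begin{theorem}[{Neighborhood covers, \cite[Theorem 4.1]{CKLMP24}}]
\label{thm:cover}
Fix $r\ge1$. Consider an undirected graph of constant degree with $O(m)$ vertices and weights in $[1,m^{O(1)}]$, under edge insertions and deletions. In amortized time $\gamma$, one can deterministically and explicitly maintain a forest $F$, a map $\Pi$ from its nodes to the vertices, and a set $S$ of its nodes, such that:
\begin{enumerate}
\item Each edge of $F$ maps to an edge of the same weight, or has weight zero and maps to a single vertex. Each vertex has at most $\gamma$ preimages.
\item Every ball of radius $r/\gamma$ is contained in $\Pi(V(T)\cap S)$ for some tree $T$ of $F$.
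\item Any two nodes of $S$ in the same tree are at distance at most $\gamma r$ in $F$.
\end{enumerate}
\end{theorem}

We also use static SSSP. On a graph with $k$ edges, integer lengths in $[-W,W]$ and no negative cycle, a shortest path tree can be computed deterministically in time $\wt O(k)\log(kW)$ \cite{HJS25}.

Our IPM borrows two devices. From \cite{Liu25} we take auxiliary edges from a root to each vertex, whose flows signal that a stored distance is stale. From \cite{CLMW26} we take return edges with degree-weighted barriers, and the insight that these make approximate centrality accurate at every vertex simultaneously. \Cref{lem:pointwise} is a version of their certificate, and the local recomputation in \cref{lem:tighten} is close to their path-reporting reduction.

\subsection{Idea \#1: Retiring vertices from a running IPM}

The number of IPM steps is governed by the total decrease of the distances, in units of $\eps$. With positive lengths each distance can fall by only $O(1)$ at the scale of interest. With negative lengths it can fall by $\Omega(m)$, so vertices that sink too far have to be deleted. But deleting a vertex destroys the flow through it. That flow may serve most of the graph, and replacing it can undo nearly all the progress made by the IPM.

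We run the IPM on the penalized lengths $\ell_e+\Theta(\eps)|\ell_e|$. When a label reaches $-4$, we grow a ball around its vertex, using the IPM weights as lengths, until little flow leaves the ball. If most of the ball has label at most $-3$, we reset the flow on the whole ball and retire those vertices, which pays for the reset. Otherwise most of the ball is reached by nearly tight paths that climb from $-4$ to above $-3$. Each such path was charged a penalty of $\Omega(\eps)$. Relaxing it with its true lengths refunds the penalty, and the resulting drop in labels pays for growing the ball.

\subsection{Idea \#2: Evaluating the dual certificate locally}

When the solver finds no good cycle, there is a potential $y^\circ$ with $|\nabla_ey^\circ-\wt g_e|\ll\wt w_e$ on every edge, and $y^\circ$ is feasible. The IPM only proves that $y^\circ$ exists. In a static graph such a potential can be read from a linear $\ell_1$-oblivious routing \cite{RGHZL22}, but the dynamic routing of \cite{CKLMP24} does not maintain the coefficients that this requires.

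Summing gradients along a short path from $a$ to $b$ estimates $y^\circ(b)-y^\circ(a)$, with error proportional to the weight of the path. So each vertex gets a rough value from a nearby landmark. These values may violate a very light edge whose endpoints use different landmarks. We repair them by taking a lower Lipschitz envelope, as in McShane's extension theorem \cite{McS34}, and show that the envelope at $v$ depends only on a small ball around $v$.

The values at the landmarks are defined recursively. A direct recursion would branch as fast as the landmark sets shrink, and a query would take linear time. We let each vertex skip levels when choosing its landmark. This confines the entire recursion to a single bunch in the sense of Thorup and Zwick \cite{TZ05}, which has size $m^{o(1)}$.

\section{Maintaining a Centered Circulation}
\label{sec:ipm}

This section sets up the IPM shared by both theorems. The analysis follows the usual pattern of \cite{CKLPPS22,BLS23,CKLMP24}.

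\begin{definition}[Network]
\label{def:network}
A \emph{network} is a directed graph $H$ with $O(m)$ edges and a root $o$. Every other vertex $v$ has a \emph{source edge} $a_v=(o,v)$ and a \emph{return edge} $r_v=(v,o)$. The remaining edges avoid $o$ and are called \emph{inner}. Each edge has a cost $|c_e|\le m^{O(1)}$ and a multiplicity $1\le\omega_e\le m^{O(1)}$. Every directed cycle must have cost at least $\eta$, where $\eta$ is a fixed inverse polynomial in $m$.
\end{definition}

Let $\Omega$ be an upper bound on $\sum_e\omega_e$ at all times. We keep a positive circulation $f$ on $H$, with potential
\[
\Phi(f)=c^\top f-\sum_e\omega_e\ln f_e .
\]
Each edge stores a snapshot $\wt f_e$ of its flow. The solver is given $\wt w_e=\omega_e/\wt f_e$ and $\wt g_e=c_e-\wt w_e$.

\begin{definition}[Centered flow]
\label{def:centered}
Let $\beta\le1/10$. The flow is \emph{centered} if $|f_e-\wt f_e|\le\beta\wt f_e$ for all $e$, and there is a potential $y$ with $y(o)=0$ whose slacks $\sigma_e=c_e-\nabla_ey$ satisfy $|\sigma_e-\wt w_e|\le\beta\wt w_e$ for all $e$.
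\end{definition}

For a centered flow all slacks are positive, and
\begin{equation}
\label{eq:centered}
\omega_e/2\le\sigma_ef_e\le2\omega_e,\qquad c^\top f=\sum_e\sigma_ef_e\le2\Omega .
\end{equation}

\paragraph{Algorithm description.} Every edge lies on a cycle through $o$ with at most three edges. Fix an inverse polynomial $\tau$ so that $\tau$ units of flow on any such cycle cost at most $1/2$. To \emph{refresh} $e$, first \emph{top it up} if $f_e<\tau$, by adding $\tau$ units along this cycle. Then update the snapshots, weights and gradients of the edges involved.

The procedure \textsc{Center} uses \cref{thm:solver} with $q=\beta/\gamma$ and $\xi=q/10$. It calls \textsc{ApplyCycle} and refreshes the reported edges until it receives a certificate.

The network starts empty, and may be \emph{edited} between calls to \textsc{Center}. An edit adds or removes vertices and edges, or changes costs, multiplicities or flows. It must leave a network with a nonnegative circulation. It ends by refreshing every edge that it touched.

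\begin{lemma}
\label{lem:ipm}
Let $\beta\ge m^{-o(1)}$. Suppose that the number of calls to \textsc{Center} plus the number of edge changes made by edits is at most $T$. Suppose that the increases in $\Phi$ caused by edits sum to at most $\Psi$, and that $T,\Psi\le m^{O(1)}$. Then every call ends with a centered flow, and the total time is $(m+T+\Psi+\Omega)\,m^{o(1)}$. Moreover, a centered flow has $|\ln f_e|=O(\log m)$ for all $e$, with a constant independent of $T$ and $\Psi$.
\end{lemma}
\begin{proof}
Before each \textsc{ApplyCycle} we have $|f_e-\wt f_e|\le\xi/\wt w_e\le\xi\wt f_e$. So $w_e=\omega_e/f_e$ satisfies $|w_e-\wt w_e|\le2\xi\wt w_e$. If a circulation $\Delta$ is applied, then $|\Delta_e|/f_e\le w_e|\Delta_e|\le2\xi$. Using $-\ln(1+x)\le-x+x^2$ for $|x|\le1/2$,
\[
\Phi(f+\Delta)-\Phi(f)\le\sum_e(c_e-w_e)\Delta_e+\sum_e(w_e\Delta_e)^2\le-q\xi+2\xi^2+4\xi^2=-4\xi^2 .
\]
A top-up inside \textsc{Center} at least doubles one flow and costs at most $1/2<\ln2$, so it also decreases $\Phi$. Hence $\Phi\le\Psi$ throughout. Snapshots are at least $\tau$, so flows stay above $\tau/2$.

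Decomposing $f$ into simple cycles gives $c^\top f\ge\Omega(\eta/m)\|f\|_1$. Together with $\Phi\le\Psi$, this shows that all flows are polynomially bounded, as the solver requires, and that $\Phi\ge-O(\Omega\log m)$. So there are $O((\Psi+\Omega\log m)/\xi^2)$ successful steps, which gives the time bound. Combining the same inequality with \eqref{eq:centered} gives the last claim.

When the solver returns a certificate, replace each $e=(u,v)$ by an arc $(u,v)$ of length $\wt g_e+\beta\wt w_e$ and an arc $(v,u)$ of length $-\wt g_e+\beta\wt w_e$. The certificate says that these arcs form no negative cycle. Their distances $y$ from $o$ satisfy $|\wt g_e-\nabla_ey|\le\beta\wt w_e$, and $\wt g_e-\nabla_ey=\sigma_e-\wt w_e$.
\end{proof}

\section{Distances at a Single Scale}
\label{sec:scale}

We now prove \cref{thm:scale}. Fix the parameters
\[
\theta=\frac\eps4,\quad \eta=\frac{\theta}{4m},\quad \delta=\frac\theta{12},\quad J=\lceil\log_2(3m)\rceil,\quad \delta'=\frac{\delta}{2J},\quad \beta=\frac1{10J},\quad R=50,\quad A=\frac{64R\ln(6m)}{\delta'} .
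\]
Let $c_e$ be the least multiple of $\eta$ that is at least $\ell_e+\theta|\ell_e|+\eta$. Then $-1\le c_e\le2$, every cycle costs at least $\eta$, and every simple path $Q$ satisfies
\begin{equation}
\label{eq:cost}
\ell(Q)+\theta|\ell|(Q)\le c(Q)\le\ell(Q)+\theta|\ell|(Q)+\theta/2 .
\end{equation}

The network $H$ consists of a new root $o$, a set $U$ of \emph{live} vertices, and some of the input edges between them as inner edges, with costs $c_e$. Each live vertex has a \emph{height} $h_v$, which is a multiple of $\eta$ and never increases. We will maintain $D(v)\le h_v$. The source edge $a_v$ has cost $h_v$, and the return edge $r_v$ has cost $R$.

Let $\vol(v)$ be one plus the number of inner edges incident to $v$, so that $\vol(U)\le3m$. The return edge $r_v$ has multiplicity $A\vol(v)$, and all other edges have multiplicity $1$. Write $z(v)$ for the distance from $o$ to $v$ in $H$. \Cref{lem:range} will show that
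\begin{equation}
\label{eq:range}
-24\le z(v)\le h_v\le4\qquad\text{for all }v\in U.
\end{equation}
In particular, cycles through $o$ cost at least $26$, so $H$ is a network. In the next two subsections we assume \eqref{eq:range}, that $D\le h$, and that the flow is centered with potential $y$.

\subsection{Keeping the heights accurate}

\begin{lemma}
\label{lem:pointwise}
For every $v\in U$ we have $0\le z(v)-y(v)\le\delta'/4$ and $f_{r_v}\le A\vol(v)$.
\end{lemma}
\begin{proof}
Let $\psi=z-y$. It is nonnegative because the slacks are positive, and $\psi(o)=0$. The triangle inequality for $z$ gives $\nabla_e\psi\le\sigma_e$.

Put $\lambda=A/(16R)$. Since $\sigma_{r_v}=R+y(v)\le2R$, \eqref{eq:centered} gives $f_{r_v}\ge4\lambda\vol(v)$. Because $f$ is a circulation, $\sum_ef_e\nabla_e(e^{\lambda\psi})=0$. Separate the return edges in this sum, and apply convexity to the others:
\[
4\lambda\sum_{v\in U}\vol(v)\big(e^{\lambda\psi(v)}-1\big)
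\le\sum_{\substack{e=(u,v)\\ v\ne o}}f_e\big(e^{\lambda\psi(v)}-e^{\lambda\psi(u)}\big)
\le\sum_{\substack{e=(u,v)\\ v\ne o}}\lambda f_e\sigma_e\,e^{\lambda\psi(v)}
\le2\lambda\sum_{v\in U}\vol(v)e^{\lambda\psi(v)} .
\]
Thus $\sum_v\vol(v)e^{\lambda\psi(v)}\le2\vol(U)\le6m$, and $\psi\le\ln(6m)/\lambda=\delta'/4$. It follows that $y\ge-25$. So $\sigma_{r_v}\ge25$, and \eqref{eq:centered} bounds $f_{r_v}$.
\end{proof}

The slack of $a_v$ is $h_v-y(v)$, so the known weight $\wt w_{a_v}$ measures how stale $h_v$ is. Define
\[
B_j=\{v\in U:\wt w_{a_v}>j\delta'\},\qquad 0\le j\le J.
\]
If $B_J$ is empty, then
\begin{equation}
\label{eq:accurate}
0\le h_v-y(v)\le\delta\qquad\text{for all }v\in U.
\end{equation}
Otherwise some $j<J$ has $\vol(B_j)\le2\vol(B_{j+1})$, because $\vol(B_0)\le2^J$.

For such a $j$, the step \textsc{Tighten} does the following. For each $v\in B_j$, it replaces $h_v$ by the minimum of $h_u+c(Q)$ over inner paths $Q$ from any $u$ to $v$ whose vertices after $u$ lie in $B_j$. This is a static SSSP computation on $O(\vol(B_j))$ edges. The step then relaxes the inner edges of the shortest path tree from the top down. Since $\ell_e\le c_e$, this preserves $D\le h$.

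\begin{lemma}
\label{lem:tighten}
\textsc{Tighten} leaves $z$ unchanged and lowers every height in $B_{j+1}$ by at least $\delta'/2$.
\end{lemma}
\begin{proof}
Each new height is the cost of an existing path from $o$, so $z$ is unchanged. Let $v\in B_{j+1}$, and take a shortest path from $o$ to $v$. If all its vertices after $o$ lie in $B_j$, the new height is $z(v)$. Otherwise the last live vertex $u\notin B_j$ on it has $h_u-z(u)\le h_u-y(u)\le(1+\beta)j\delta'$. In both cases the new height is at most $z(v)+(1+\beta)j\delta'$.

By \cref{lem:pointwise}, the old height was at least $z(v)+(1-\beta)(j+1)\delta'-\delta'/4$. The difference is at least $(3/4-\beta(2j+1))\delta'\ge\delta'/2$.
\end{proof}

\subsection{Handling deep vertices}

Suppose now that \eqref{eq:accurate} holds and that some vertex $x$ has $h_x\le-4$. We begin with a standard ball-growing argument \cite{LR99}. Run Dijkstra's algorithm from $x$ along the inner edges, with lengths $\wt w_e$. Stop as soon as the set $X$ of scanned vertices satisfies
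\begin{equation}
\label{eq:ball}
\sum_{e\text{ inner, leaving }X}1/\wt w_e\le A\vol(X).
\end{equation}
This takes time $\wt O(\vol(X))$.

\begin{lemma}
\label{lem:ball}
Every vertex of $X$ is within $\wt w$-distance $\delta$ of $x$.
\end{lemma}
\begin{proof}
Let $t(u)$ be the $\wt w$-distance from $x$ to $u$, and let $X_r=\{u:t(u)\le r\}$. Define
\[
\nu(r)=1+\sum_{\substack{e=(u,v)\text{ inner}\\ u\in X_r}}\min\{1,(r-t(u))/\wt w_e\}.
\]
This function is continuous and piecewise linear, with $\nu(0)=1$ and $\nu(r)\le\vol(X_r)\le3m$. Each edge leaving $X_r$ contributes $1/\wt w_e$ to its right derivative. If \eqref{eq:ball} failed for every $X_r$ with $r\le\delta$, then $\nu'\ge A\nu$ on $[0,\delta]$. This gives $\nu(\delta)\ge e^{A\delta}>3m$, a contradiction.
\end{proof}

Split $X$ into $X^+=\{v\in X:h_v>-3\}$ and $X^-=X\setminus X^+$.

If $\vol(X^+)\ge\vol(X)/2$, we perform \textsc{Refund}. This step relaxes the edges of the Dijkstra tree from the top down, and then lowers each height in $X^+$ by $\theta/4$.

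\begin{lemma}
\label{lem:refund}
\textsc{Refund} preserves $D\le h$.
\end{lemma}
\begin{proof}
Let $Q$ be the tree path from $x$ to $v\in X^+$. Then $c(Q)=y(v)-y(x)+\sigma(Q)$, and $0\le\sigma(Q)\le2\delta$ by \cref{lem:ball}. Using \eqref{eq:accurate}, with heights taken before the step,
\[
1-\delta\le h_v-h_x-\delta\le c(Q)\le h_v-h_x+3\delta .
\]
By \eqref{eq:cost} and $\theta\le1/4$, the lower bound forces $|\ell|(Q)\ge1/2$. So after the relaxations,
\[
D(v)\le h_x+\ell(Q)\le h_x+c(Q)-\theta/2\le h_v+3\delta-\theta/2=h_v-\theta/4 .\qedhere
\]
\end{proof}

If instead $\vol(X^-)>\vol(X)/2$, we perform \textsc{Retire}, which is the following edit.
\begin{enumerate}
\item For each inner edge $e=(u,v)$ leaving $X$, add $f_e$ to the flow on $a_v$. For each inner edge $e=(u,v)$ entering $X$, add $f_e$ to the flow on $r_u$.
\item Set the flow to zero on every edge of $H$ incident to $X$.
\item Delete $X^-$ and its edges from $H$, and add $X^-$ to $K$. Adjust the multiplicities of the return edges of the neighbors, and refresh all touched edges.
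\end{enumerate}

\begin{lemma}
\label{lem:retire}
\textsc{Retire} leaves a circulation, touches $O(\vol(X))$ edges, and increases $\Phi$ by $O(A\vol(X)\log m)$.
\end{lemma}
\begin{proof}
After the second step, flow is conserved at every live vertex, and hence at $o$. Let $F_{\rm out}$ and $F_{\rm in}$ be the old flows on inner edges leaving and entering $X$. By \eqref{eq:ball}, $F_{\rm out}\le2A\vol(X)$. Conservation on $X$ and \cref{lem:pointwise} give
\[
F_{\rm in}\le F_{\rm out}+\sum_{v\in X}f_{r_v}\le3A\vol(X).
\]
The cost of any circulation equals its cost measured in the slacks $\sigma$, which are positive. So the first two steps increase $c^\top f$ by at most $\delta F_{\rm out}+2RF_{\rm in}=O(A\vol(X))$. The top-ups add $O(\vol(X))$.

Raising a flow only lowers its barrier term. The edges that are reset or deleted have total multiplicity $O(A\vol(X))$, and the other multiplicities change by $O(A\vol(X))$ in total. All the logarithms involved are $O(\log m)$, by \cref{lem:ipm}.
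\end{proof}

\subsection{Single-scale algorithm}

\paragraph{Algorithm description.} The procedure \textsc{Repair} repeats the following loop.
\begin{enumerate}
\item Call \textsc{Center}.
\item If $B_J\ne\emptyset$, perform \textsc{Tighten}.
\item Otherwise, if some $h_x\le-4$, grow $X$ from $x$ and perform \textsc{Refund} or \textsc{Retire}.
\item Otherwise, stop.
\end{enumerate}
We store the live vertices in search trees ordered by $\wt w_{a_v}$ and by $h_v$, with volume sums. The tests and the choice of $j$ then take polylogarithmic time.

An input edge $e=(u,v)$ is \emph{eligible} if it has never been added to $H$, its tail $u$ is live with $h_u\le2$, and $v\notin K$. After each update we process the following events one at a time until none remain, and we call \textsc{Repair} after each.
\begin{itemize}
\item A new seed $u$. Set $D(u)\gets\min\{D(u),0\}$. If $u$ is live, set $h_u\gets\min\{h_u,0\}$. If it is neither live nor retired, make it live with $h_u=0$.
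\item An eligible edge $e=(u,v)$. If $v$ is not live, relax $e$ and make $v$ live with $h_v=h_u+c_e$. Then add $e$ to $H$ and adjust the multiplicities of $r_u$ and $r_v$.
\end{itemize}
New edges of $H$ start with zero flow and are topped up. To find eligible edges, we scan the out-edges of $u$ once, when its height first becomes at most $2$, and we test each later edge on arrival.

\begin{lemma}
\label{lem:range}
The bounds \eqref{eq:range} hold throughout.
\end{lemma}
\begin{proof}
Heights start at most $4$ and never increase, and $z(v)\le h_v$ because of the edge $a_v$. For the lower bound, consider the state just before an event. All heights exceed $-4$ and \eqref{eq:accurate} holds, so $-5\le y\le4$. Since slacks are positive, every inner path costs at least $-9$.

The event adds at most one inner edge, of cost at least $-1$. So every simple inner path costs at least $-19$ until the next event. Immediately after the event all heights are at least $-5$, so $z\ge-24$. During \textsc{Repair}, the step \textsc{Tighten} preserves $z$, and \textsc{Retire} can only increase it. The step \textsc{Refund} only creates heights above $-5$, so it also preserves $z\ge-24$.
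\end{proof}

\begin{proof}[Proof of \cref{thm:scale}]
\Cref{item:retired} holds because $D\le h$. For \cref{item:paths} we may assume that $P$ is simple, since removing a cycle increases neither $\ell(P)$ nor $|\ell|(P)$. We claim that $P$ lies in $H$ once no event remains.

Its first vertex is live with height at most $0$. If a prefix $Q$ ending at $u$ lies in $H$, then \eqref{eq:accurate} and \eqref{eq:cost} give
\[
h_u\le z(u)+\delta\le c(Q)+\delta\le\ell(Q)+2\theta\le2.
\]
The next edge of $P$ is not eligible, so it has been added. It has not been deleted, because $P$ avoids $K$. This proves the claim, and the same inequality with $Q=P$ gives $D(v)\le\ell(P)+\eps$.

For the running time, note that each height falls by at most $28$ in total. Also, $\vol(v)$ never exceeds one plus the final degree of $v$ in the input. By \cref{lem:tighten}, the volumes $\vol(B_j)$ over all \textsc{Tighten} steps sum to $O(m/\delta')$. Likewise, the volumes $\vol(X)$ over all \textsc{Refund} steps sum to $O(m/\theta)$. Each vertex is retired at most once, so the volumes $\vol(X)$ over all \textsc{Retire} steps sum to $O(m)$. Each step takes time near-linear in its volume, so the work outside \textsc{Center} is $m^{1+o(1)}/\eps$.

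Lowering a height decreases $\Phi$. Each of the $O(m)$ events increases $\Phi$ by $O(A\log m)$, and \cref{lem:retire} accounts for the remaining increases. Therefore \cref{lem:ipm} applies with $T,\Psi,\Omega=\wt O(m/\eps)$.
\end{proof}

\section{Local Access to a Potential}
\label{sec:oracle}

The next theorem turns an existence certificate into a function that can be queried. Distances and connectivity in this section ignore edge directions.

\begin{theorem}
\label{thm:oracle}
There is $\chi=m^{o(1)}$ such that the following holds for every given $\beta>0$. Consider a graph with $O(m)$ vertices and edges, with weights $w_e\in[m^{-O(1)},m^{O(1)}]$ and gradients $g_e$, under polynomially many edge insertions and deletions. A deterministic data structure has initialization time $m^{1+o(1)}$ and amortized update time $m^{o(1)}$. Whenever the graph is connected and some $y^\circ$ satisfies $|\nabla_ey^\circ-g_e|\le\beta w_e$ for all $e$, it can evaluate a function $y$ with
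\[
|\nabla_ey-g_e|\le\chi\beta w_e\qquad\text{for all }e.
\]
Each evaluation takes worst-case time $m^{o(1)}$, and $y$ does not depend on the queries.
\end{theorem}

We may assume constant degree. Replace each vertex by a path containing a representative and one node per incident edge, drawn from a fixed pool of nodes. Give the path edges gradient $0$ and a weight so small that each path is lighter than any original edge. Then $y^\circ$ extends to be constant on each path, and we lose a factor of $3$ in $\chi$. By scaling, assume all weights are at least $1$.

Let $d$ be the shortest path metric of $w$, and fix a representative $o$. Unused nodes are isolated. At query time we consider only the component of $o$.

\subsection{Approximate distances and gradient sums}

Run \cref{thm:cover} for every power of two $r$ up to a large enough polynomial. For $a\ne b$, let $\bd(a,b)=\gamma r$ for the least $r$ at which $a$ and $b$ have preimages in $S$ in a common tree. Let $g(a,b)$ be the signed sum of gradients along one such tree path from $a$ to $b$, chosen by a fixed rule. Put $\bd(a,a)=g(a,a)=0$. With $\alpha=2\gamma^2$, we have
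\begin{equation}
\label{eq:approx}
d(a,b)\le\bd(a,b)\le\alpha\,d(a,b),\qquad |g(a,b)-(y^\circ(b)-y^\circ(a))|\le\beta\,\bd(a,b).
\end{equation}

Store the forests as balanced Euler tour trees \cite{HK99}, recording the signed gradient on each traversal of an edge. A path sum is then a difference of prefix sums, so $\bd(a,b)$ and $g(a,b)$ take time $m^{o(1)}$ to compute.

We can also keep a set of marked vertices at a cost of $m^{o(1)}$ per change, by marking their preimages in $S$. Scanning the trees of a vertex $v$ in increasing order of $r$ lists the marked vertices in order of $\bd(v,\cdot)$, in time $m^{o(1)}$ each. None of these queries alters the data structure.

\subsection{Landmarks}

Let $\Lambda=\lceil\log\log m\rceil$, $k=\lceil|V|^{1/\Lambda}\rceil$, $N=k^\Lambda$, and $k'=\lceil6k\ln N\rceil$. Then $k'=m^{o(1)}$ and $N=m^{1+o(1)}$. We maintain marked sets
\[
V=V_0\supseteq V_1\supseteq\dots\supseteq V_\Lambda=\{o\}.
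\]
The \emph{level} of $v$ is the largest $j$ with $v\in V_j$. The construction combines deterministic hitting sets \cite{RTZ05} with the device of promoting the endpoints of updated edges \cite{KMP24}.

At each update, add both endpoints of the edge to $V_1,\dots,V_{\Lambda-1}$. For $1\le j<\Lambda$, rebuild $V_j$ initially and after every $N/k^j$ updates, handling smaller $j$ first. To rebuild $V_j$, list for each $v\in V_{j-1}$ its $k'$ nearest vertices of $V_{j-1}$ under $\bd$, or all those at finite distance if there are fewer. Let $V_j$ consist of $o$ and a greedy hitting set for the lists of full length.

\begin{lemma}
\label{lem:landmarks}
The sets $V_j$ are maintained in amortized time $m^{o(1)}$. If $v$ has level $j<\Lambda$, then at most $k'$ vertices $a\in V_j$ satisfy $d(v,a)<d(v,V_{j+1})/\alpha$.
\end{lemma}
\begin{proof}
The greedy hitting set has size at most $|V_{j-1}|/(6k)+1$, and at most $2N/k^j$ vertices are added before the next rebuild. By induction, $|V_j|\le6N/k^j$. A rebuild of $V_j$ takes time $|V_{j-1}|\,m^{o(1)}$, which gives the amortized bound. The second claim holds for $j=\Lambda-1$ because $|V_{\Lambda-1}|\le6k\le k'$.

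Let $j<\Lambda-1$ and $r=d(v,V_{j+1})$. Call a vertex \emph{dirty} if an incident edge was updated since the last rebuild of $V_{j+1}$. All dirty vertices lie in $V_{j+1}$, and $V_j$ has gained only dirty vertices since that rebuild.

Consider a path from $v$ of weight less than $r$, either in the current graph or in the graph at the rebuild. Its prefix up to the first dirty vertex would exist in both graphs, contradicting the definition of $r$. So the path contains no dirty vertex and exists in both graphs. Thus distances from $v$ that are less than $r$ are the same at both times.

At the rebuild, each vertex $a$ in the statement therefore belonged to $V_j$ and had $\bd(v,a)<r$. If the list of $v$ was not full, it contained all of them. If it was full, it contained a vertex of $V_{j+1}$, which had $\bd$-distance at least $r$ from $v$. So again it contained all of them.
\end{proof}

\subsection{Defining the potential}

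Let $C=25\alpha^3$. For $0\le j<\Lambda$, define
\[
\rho_j(v)=\min_{i>j}C^{j-i}d(v,V_i),\qquad \overline\rho_j(v)=\min_{i>j}C^{j-i}\,\bd(v,V_i).
\]
The following properties are immediate, for $j<i<\Lambda$:
\begin{equation}
\label{eq:rho}
\rho_j\le\overline\rho_j\le\alpha\rho_j,\qquad |\rho_j(u)-\rho_j(v)|\le d(u,v)/C,\qquad C^{i-j}\rho_j\le\rho_i .
\end{equation}
The \emph{pivot} $p_j(v)$ is a vertex of $V_i$ that attains the minimum defining $\overline\rho_j(v)$, with ties broken by a fixed rule. Thus a vertex prefers a landmark of higher level unless that landmark is much farther away.

Set $M_\Lambda=1$, and for $j<\Lambda$ set
\[
\lambda_j=8\alpha C^\Lambda M_{j+1}+1,\qquad M_j=\alpha(\lambda_j+1).
\]
Then $M_0\le(10\alpha^2C^\Lambda)^\Lambda=m^{o(1)}$.

We define $y$ from the top down, starting from $y(o)=0$. Suppose it is defined on $V_{j+1}$. Give each $x\in V_j$ the rough value $\widehat y_j(x)=y(p_j(x))+g(p_j(x),x)$. For $v\in V_j$, let
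\begin{equation}
\label{eq:envelope}
y(v)=\min\Big\{\widehat y_j(x_0)+\sum_{i=1}^t\big(g(x_{i-1},x_i)+\beta\lambda_j\,\bd(x_{i-1},x_i)\big)\Big\},
\end{equation}
where the minimum is over all chains $x_0,\dots,x_t=v$ in $V_j$ with $t\ge0$. By \eqref{eq:approx}, a closed subchain contributes a nonnegative amount, so the minimum is attained. Write $\err=(y-y^\circ)/\beta$.

\begin{lemma}
\label{lem:envelope}
Every optimal chain in \eqref{eq:envelope} has $\sum_i\bd(x_{i-1},x_i)\le\rho_j(v)$. The definition leaves $y$ unchanged on $V_{j+1}$, and $|\err(u)-\err(v)|\le M_j\,d(u,v)$ for all $u,v\in V_j$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The last claim is trivial for $V_\Lambda$. Let $\widehat\err=(\widehat y_j-y^\circ)/\beta$ and $\mu(x)=\bd(x,p_j(x))$, so that $\mu(x)\le\alpha C^\Lambda\rho_j(x)$. By \eqref{eq:approx}, $|\widehat\err(x)-\err(p_j(x))|\le\mu(x)$. The inductive hypothesis and \eqref{eq:rho} then give, for $x,v\in V_j$,
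\[
|\widehat\err(x)-\widehat\err(v)|\le2M_{j+1}\big(\mu(x)+\mu(v)+d(x,v)\big)\le\frac{\lambda_j-1}{2}\big(\rho_j(v)+d(x,v)\big).
\]
Consider a chain ending at $v$, with total $\bd$-length $b\ge d(x_0,v)$ and value $Y$. By \eqref{eq:approx},
\[
\frac{Y-y^\circ(v)}{\beta}\ge\widehat\err(x_0)+(\lambda_j-1)b\ge\widehat\err(v)+\frac{\lambda_j-1}{2}\big(b-\rho_j(v)\big).
\]
If $b>\rho_j(v)$, the chain consisting of $v$ alone is strictly better. This proves the first claim.

If $v\in V_{j+1}$, then $\rho_j(v)=0$ and $p_j(v)=v$, so the value at $v$ is unchanged. Finally, appending $v$ to an optimal chain for $u$ shows that $\err(v)\le\err(u)+(\lambda_j+1)\bd(u,v)\le\err(u)+M_j\,d(u,v)$. The same holds with $u$ and $v$ exchanged.
\end{proof}

\subsection{Answering a query}

To evaluate $y$ at a vertex $a$ of level $j<\Lambda$, list
\[
N(a)=\{x\in V_j:\bd(a,x)\le\alpha\,\overline\rho_j(a)\}.
\]
By \cref{lem:envelope}, this set contains every optimal chain for $a$. Recursively evaluate $y$ at $p_j(x)$ for each $x\in N(a)$, and then solve \eqref{eq:envelope} on $N(a)$ by Bellman--Ford. Values are memoized for the duration of the query.

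\begin{lemma}
\label{lem:query}
In a query at $v$, for each $j<\Lambda$, the union of the sets $N(a)$ over all evaluated vertices $a$ of level $j$ has size at most $k'$.
\end{lemma}
\begin{proof}
We show by induction along the recursion that each evaluated vertex $a$ of level $j<\Lambda$ satisfies
\begin{equation}
\label{eq:bunch}
d(v,a)\le4\alpha\,\rho_j(v).
\end{equation}
This holds for $a=v$. Suppose it holds for $a$, write $\rho=\rho_j(v)$, and let $x\in N(a)$. By \eqref{eq:rho}, $\rho_j(a)\le2\rho$. Therefore
\[
d(v,x)\le4\alpha\rho+\alpha^2\rho_j(a)\le6\alpha^2\rho,
\]
and in turn $\rho_j(x)\le2\rho$. If the pivot $p=p_j(x)$ was chosen from $V_i$, then $d(x,p)\le C^{i-j}\,\overline\rho_j(x)\le2\alpha C^{i-j}\rho$. Hence $d(v,p)\le4\alpha C^{i-j}\rho$. Either $p=o$, or $p$ has a level $i'$ with $i\le i'<\Lambda$. In the latter case $C^{i-j}\rho\le\rho_{i'}(v)$ by \eqref{eq:rho}, which proves \eqref{eq:bunch} for $p$.

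Now fix an evaluated vertex $a$ of level $j$, and let $r=d(v,V_{j+1})\ge C\rho_j(v)$. We have $r>0$, since otherwise \eqref{eq:bunch} would give $a=v\in V_{j+1}$. We have shown that the union in the statement, which contains $a$, lies within distance $6\alpha^2r/C$ of $v$. So $d(a,V_{j+1})\ge r/2$, while the union lies within distance $12\alpha^2r/C<r/(2\alpha)$ of $a$. Apply \cref{lem:landmarks} to $a$.
\end{proof}

\begin{proof}[Proof of \cref{thm:oracle}]
For an edge $e=(u,v)$, \cref{lem:envelope} with $j=0$ gives
\[
|\nabla_ey-g_e|\le\beta M_0\,d(u,v)+\beta w_e\le(M_0+1)\beta w_e .
\]
By \cref{lem:query}, a query evaluates at most $\Lambda k'$ vertices other than $o$, each using a set of at most $k'$ vertices. So it takes time $m^{o(1)}$. The update time follows from \cref{thm:cover} and \cref{lem:landmarks}.
\end{proof}

\section{Main Algorithms}
\label{sec:main}

\begin{proof}[Proof of \cref{thm:main}]
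If $\eps<1/m$, we can afford to run static SSSP after every insertion. So assume $\eps\ge1/m$. For each power of two $L\in[1,2mW]$, run two instances of \cref{thm:scale} on the edges with $|\ell_e|\le L$.
\begin{itemize}
\item The first has lengths $\ell_e/L$, accuracy $\eps/2$, and the single seed $s$. Call its labels $D_L$ and its retired set $K_L$.
\item The second has lengths $\max\{\ell_e,0\}/L$, accuracy $1$, and seed set $K_L$. Its labels $D_L^+$ are nonnegative, so it retires no vertex.
\end{itemize}
There are $O(\log(mW))$ instances, which gives the claimed time.

Start with $\wt d(s)=0$ and $\wt d=\infty$ elsewhere. Whenever an instance relaxes an edge, relax the same edge in $\wt d$ using its true length. If this strictly lowers the label of its head, make the edge the parent of its head. This is a run of the classical label-correcting method on a graph without negative cycles. So the parent pointers form a tree rooted at $s$ on the vertices with finite labels, and $d_G(s,v)\le\ell(\pi_{s,v})\le\wt d(v)$ \cite[Chapter 7]{Tar83}.

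By induction over the operations,
\[
\wt d\le L\,D_L\qquad\text{and}\qquad\wt d\le L\,(D_L^+-3).
\]
For the second inequality, note that a vertex already has $\wt d\le-3L$ when it becomes a seed, by \cref{item:retired} of \cref{thm:scale}.

Let $P$ be a path from $s$ to $v$, which we may assume is simple. Let $L\ge1$ be the least power of two with $|\ell|(P)\le L$. If $P$ meets $K_L$, apply the second instance to a suffix of $P$ that starts in $K_L$. This gives $D_L^+(v)\le2$, so $\wt d(v)\le-L\le\ell(P)$.

Otherwise the first instance gives $\wt d(v)\le\ell(P)+\eps L/2$. If $|\ell|(P)\ge1$, then $L/2\le|\ell|(P)$ and we are done. If $|\ell|(P)=0$, then $\wt d(v)\le1/2$, and $\wt d(v)\le0$ because finite labels are integers.
\end{proof}

\begin{proof}[Proof of \cref{thm:dual}]
Let $W$ bound the absolute values of the lengths, and put $\eta=1/(300m^3)$. Form a network from all the vertices of $G$ and a new root. Inner edges are the edges of $G$, with costs $\ell_e+\eta$. Source edges cost $0$, return edges cost $mW+1$, and all multiplicities are $1$. Every cycle costs at least $\eta$, and every cycle through the root costs at least $1$.

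Call \textsc{Center} with $\beta=1/(10\chi)$ after each insertion. Each new edge of the network increases $\Phi$ by $O(\log m)$, so the total time is $m^{1+o(1)}$ by \cref{lem:ipm}. Pass every change of $\wt w$ and $\wt g$ to \cref{thm:oracle}. A centered flow satisfies the hypothesis of that theorem. So we can evaluate a function $y$ whose slacks satisfy
\[
\sigma_e:=c_e-\nabla_ey\ge0.9\,\wt w_e>0\qquad\text{for all }e.
\]

It remains to remove the perturbation $\eta$. Call an edge of $G$ \emph{tight} if it lies on a cycle of length zero. As in the algorithm for strongly connected components in \cite{CKLMP24}, we recognize these edges by their large flows.

The slacks on a simple cycle of length zero sum to at most $m\eta$. So a tight edge has $\wt w_e\le2m\eta$ and $|\ell_e-\nabla_ey|\le m\eta$. If $e$ is not tight, every simple cycle of the network through $e$ costs at least $1$. Decomposing $f$ into cycles and using \eqref{eq:centered} gives $f_e\le c^\top f\le6m$. Hence $\wt w_e\ge1/(7m)$ and $\sigma_e\ge1/(8m)$.

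Thus the weight of an edge after \textsc{Center} tells us whether it is tight. Tight edges remain tight, so by inspecting the refreshed edges we can maintain their connected components with union--find. Let $u_v$ be the representative of the component of $v$, and define
\[
\phi(v)=y(u_v)+\operatorname{round}\big(y(v)-y(u_v)\big).
\]
Summing along an undirected path of tight edges shows that $y(v)-y(u_v)$ is within $m^2\eta$ of an integer. So $|\phi-y|\le m^2\eta$.

If $e$ is tight, then $\nabla_e\phi$ is an integer within $3m^2\eta<1$ of $\ell_e$, so it equals $\ell_e$. If $e$ is not tight, then $\ell_e-\nabla_e\phi\ge1/(8m)-\eta-2m^2\eta>0$. A query for $\phi(v)$ uses one find and two evaluations of $y$.
\end{proof}

\begin{proof}[Proof of the corollary]
Apply \cref{thm:dual} with all lengths zero. The components of tight edges are then the strongly connected components. The function $-\phi$ is constant on each of them and strictly increases along every edge between two of them. Order the components by $-\phi$, and break ties by the index of the representative.
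\end{proof}

\paragraph{Remarks.} We do not achieve near-linear time. The proof of \cref{thm:main} loses only logarithmic factors and a fixed power of the overhead in \cref{thm:solver}. A solver with polylogarithmic overhead would therefore give total time $\wt O(m\eps^{-1}\log W)$, but it would also be a major advance for static minimum-cost flow (see \cite{KMPS26}).

Our topological order is implicit, and we do not know how to maintain it as an explicit list in almost-linear time. We also leave open the decremental counterpart of \cref{thm:dual}, namely reporting the paths behind the distance estimates of \cite{CLMW26}.

\end{document}
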